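\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=1.2in]{geometry}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\KK}{\mathbb{K}}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rmrk}[defn]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
\numberwithin{equation}{section}

\title[Finite multiplicities for mod $p$ representations]{Finite multiplicities for mod $p$ representations \protect\\ on $p$-adic spherical varieties}
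\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\bH$ be a spherical subgroup of a connected reductive group $\bG$ over a finite extension $F$ of $\mathbb{Q}_p$. We prove that every finitely generated admissible representation of $\bG(F)$ in characteristic $p$ has a finite-dimensional space of $\bH(F)$-invariant linear forms. The group $\bG$ need not be split and $\bH$ need not be wavefront. We deduce a finiteness theorem for $p$-adic Banach space representations. We also prove that supersingular representations are never distinguished by symmetric subgroups of smaller split rank. The proofs combine degenerations of $\bH$ with the noetherian property of Iwasawa algebras.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $F$ be a finite extension of $\mathbb{Q}_p$ with uniformizer $\varpi$ and residue field of order $q$. We write algebraic $F$-groups in boldface and their groups of $F$-points in ordinary type. Let $\bG$ be a connected reductive $F$-group with center $\bZ$. An $F$-subgroup $\bH \subset \bG$ is \emph{spherical} if a Borel subgroup of $\bG_{\overline{F}}$ has an open orbit on $(\bH \backslash \bG)_{\overline{F}}$. For a smooth representation $\pi$ of $G$ and a subgroup $L \subset G$ let
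$$\pi_L := \pi / \langle hv - v \: : \: h \in L, \ v \in \pi \rangle.$$
The dual of $\pi_H$ is the space of $H$-invariant linear forms on $\pi$. Its dimension is the multiplicity of $\pi$ in the space of smooth functions on $H \backslash G$.

The first problem in harmonic analysis on spherical varieties is to show that these multiplicities are finite. For real groups this was done by Kobayashi--Oshima \cite{KO}. For complex representations of $p$-adic groups it was done by Delorme \cite{Delorme} when $\bH$ is symmetric, and by Sakellaridis--Venkatesh \cite{SV} when $\bG$ is split and $\bH$ is wavefront. Related finiteness theorems for Hecke modules are proved in \cite{Sak} and \cite{AAG}. The wavefront condition excludes pairs such as $\GL_n \subset \SO_{2n+1}$ for $n \geq 2$, and we know of no proof in the literature that removes it.

In this paper we solve the problem for coefficients of characteristic $p$. Here the arguments just cited break down even for symmetric spaces, since one cannot average over open pro-$p$ subgroups. A case-by-case approach is also out of reach, because supersingular representations have not been classified for most groups. The closest earlier results known to us are those of Kohlhaase \cite{Kohlhaase} and Abe--Henniart--Vign\'{e}ras \cite{AHV}. They show that an infinite-dimensional irreducible admissible mod $p$ representation has no nonzero smooth linear form, which settles the case of a diagonal subgroup $\bH \subset \bH \times \bH$.

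\subsection{Main results}
Fix a field $C$ of characteristic $p$. Unless we say otherwise, representations are smooth and have coefficients in $C$.

\begin{thm} \label{mainthm}
Let $\bH \subset \bG$ be a spherical subgroup and let $H_0 \subset H$ be a subgroup of finite index. If $\pi$ is a finitely generated admissible representation of $G$, then
$$\dim_C \pi_{H_0} < \infty.$$
\end{thm}

The proof is an induction over the degenerations of $\bH$. Boundary degenerations also organize the complex theory in \cite{SV}, and we pass relations from a degeneration back to $\bH$ as Kato--Takano \cite{KT} do for symmetric spaces. In the wavefront case the degenerations contain unipotent radicals of parabolic subgroups, and one can appeal to Jacquet modules. In general they do not.

Our substitute has two steps. First we show that if $\pi_{H_0}$ is infinite-dimensional, then $\pi$ maps nontrivially to functions which transform by a transcendental character of an open subgroup of the normalizer of $\bH$, and which are compactly supported modulo that subgroup. Then we rule this out in Proposition \ref{keyprop}, using the fact that admissible mod $p$ representations are artinian over compact open subgroups.

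\begin{rmrk}
The second step is the only place where the characteristic of $C$ matters. It has no direct analogue over $\mathbb{C}$, and we do not settle the problem for complex coefficients. Our methods also do not apply when $F$ has characteristic $p$.
\end{rmrk}

\subsection{Applications to distinguished representations}
Theorem \ref{mainthm} gives finite multiplicities for twisted periods and for Banach space representations.

\begin{cor} \label{maincor}
Let $\bH \subset \bG$ be a spherical subgroup.
\begin{enumerate}[{\normalfont (i)}]
\item Let $C = \overline{\mathbb{F}}_p$. For every irreducible admissible representation $\pi$ of $G$ and every smooth character $\chi$ of $H$, the space $\Hom_H(\pi, \chi)$ is finite-dimensional.
\item Let $\Pi$ be a unitary Banach space representation of $G$ over a finite extension $K$ of $\mathbb{Q}_p$. Suppose the reduction $\overline{\Pi}$ of a $G$-stable unit ball is admissible and finitely generated. Then
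$$\dim_K \Hom^{\mathrm{cont}}_H(\Pi, K) \leq \dim \overline{\Pi}_H < \infty.$$
\end{enumerate}
\end{cor}

The second step of the proof also yields a vanishing theorem. We call $\pi$ \emph{cuspidal} if $\pi_U = 0$ for the unipotent radical $\mathbf{U}$ of every proper parabolic $F$-subgroup. If $C$ is algebraically closed, supersingular irreducible admissible representations are cuspidal by \cite{AHV}. Wavefront decompositions are defined in Section \ref{vansec}. Every symmetric subgroup has one.

\begin{thm} \label{vanthm}
Suppose that $\bH$ has a wavefront decomposition and that $\bH\bZ$ has smaller $F$-rank than $\bG$. Let $\pi$ be an admissible cuspidal representation of $G$ with a central character. Then $\pi_{H_0} = 0$ for every subgroup $H_0 \subset H$ of finite index.
\end{thm}

For example, a supersingular representation of $\GL_{2n}(F)$ has no nonzero linear form invariant under $\Sp_{2n}(F)$, or under $\GL_n(E)$ for a quadratic extension $E/F$. Likewise three supersingular representations of $\PGL_2(F)$ admit no nonzero invariant trilinear form. For complex supercuspidal representations, linear forms of the last two kinds often exist.

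\subsection{Degenerations of spherical subgroups}
The geometric input is the following statement about $F$-points. It is adapted from the theory of limits of spherical subalgebras \cite{Brion} and of boundary degenerations \cite{SV}. We prove it in full because we need it for non-split groups.

\begin{thm} \label{degthm}
Let $\bH \subset \bG$ be a connected spherical subgroup with normalizer $\bN$. There is a locally constant function $\delta \colon N \backslash G \rightarrow \mathbb{Z}$, proper and bounded below, with the following property. Let $z \in N$ and let $(g_n)$ be a sequence in $G$ with $\delta(g_n) \rightarrow \infty$. After passing to a subsequence, there is a connected spherical $F$-subgroup $\bH'$, with normalizer $\bN'$, such that:
\begin{enumerate}[{\normalfont (i)}]
\item $\dim \bN' > \dim \bN$.
\item Every element of $H'$ is the limit of a sequence $h_n \in g_n^{-1} H g_n$.
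\item For some $e \geq 1$ there is a sequence $z_n \in g_n^{-1} z^e H g_n$ converging to an element $z' \in N'$.
\item The limit $\beta(g) := \lim_n (\delta(g_n g) - \delta(g_n))$ exists for all $g \in G$. There are $\mu \in N'$ and $b > 0$ with $\beta(\mu g) = \beta(g) - b$ for all $g \in G$.
\end{enumerate}
\end{thm}

\section{Construction of the degenerations}

\subsection{Algebraic groups over $F$}
We will use three standard facts. Let $\bL$ be a linear algebraic $F$-group.
\begin{enumerate}
\item[(A1)] There is a subgroup $\mathbf{S} \ltimes \mathbf{U}_0 \subset \bL$, with $\mathbf{S}$ a split torus and $\mathbf{U}_0$ unipotent, such that $SU_0$ is cocompact in $L$. If $\bL \subset \bG$, there is a minimal parabolic $F$-subgroup of $\bG$, with unipotent radical $\mathbf{U}$ and a maximal split torus $\mathbf{A}$, such that $\mathbf{S} \subset \mathbf{A}$ and $\mathbf{U}_0 \subset \mathbf{U}$ \cite[8.2, 9.3]{BT}.
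\item[(A2)] The set $H^1(F, \bL)$ is finite \cite{BS}. In particular, for a surjective homomorphism of linear algebraic $F$-groups, the image of the map on $F$-points has finite index.
\item[(A3)] A smooth morphism of finite type $F$-schemes has a continuous local section on $F$-points through any given $F$-point. In particular, if $\bL \subset \bG$ then $L \backslash G$ is open and closed in $(\bL \backslash \bG)(F)$.
\end{enumerate}

For $m \geq 1$ let $L^{(m)}$ be the subgroup of $L$ generated by the $m$th powers.

\begin{lem} \label{powers}
The subgroup $L^{(m)}$ is open, normal and of finite index in $L$. Every subgroup of finite index in $L$ contains $L^{(m)}$ for some $m$.
\end{lem}

\begin{proof}
The $m$th power map is a local homeomorphism at $1$, so $L^{(m)}$ is open. It contains the divisible group $U_0$ and a subgroup of finite index in $S$. By (A1) it is therefore cocompact, and hence of finite index. A normal subgroup of index $m$ contains $L^{(m)}$.
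\end{proof}

\subsection{Toroidal embeddings}
For the rest of this section $\bH$ is a connected spherical subgroup with Lie algebra $\fh \subset \fg$. Its normalizer $\bN$ is the stabilizer of $\fh$, and $\bN/\bH$ is diagonalizable by \cite{BP}. We let $\bG$ act on the Grassmannian of $\fg$ on the right by $\fh \cdot g = \Ad(g^{-1})\fh$. We recall the local structure theorem.

\begin{thm}[{\cite{BLV}, \cite[\S 29]{Timashev}}] \label{LST}
Let $X$ be a spherical homogeneous space for a connected reductive group $\bG_1$ over $\overline{F}$, and let $\bB_1$ be a Borel subgroup. There exist a smooth projective equivariant embedding $\overline{X}$ of $X$, a parabolic subgroup $\mathbf{Q} = \mathbf{M}\mathbf{U}_Q$ containing $\bB_1$, a $\mathbf{Q}$-stable open subset $\overline{X}_0 \subset \overline{X}$, and an $\mathbf{M}$-stable closed subvariety $Y \subset \overline{X}_0$ such that:
\begin{enumerate}[{\normalfont (i)}]
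\item $\overline{X}_0$ meets every $\bG_1$-orbit, and $X \cap \overline{X}_0$ is the open $\bB_1$-orbit.
\item The action map $Y \times \mathbf{U}_Q \rightarrow \overline{X}_0$ is an isomorphism.
\item $[\mathbf{M}, \mathbf{M}]$ acts trivially on $Y$, and $Y$ is a toric variety for a quotient of $\mathbf{M}/[\mathbf{M}, \mathbf{M}]$.
\end{enumerate}
\end{thm}

\begin{lem} \label{toroidal}
\leavevmode
\begin{enumerate}[{\normalfont (i)}]
\item If $\fh'$ lies in the Zariski closure of $\fh \cdot \bG$, then over $\overline{F}$ there is a Borel subalgebra $\mathfrak{b}'$ with $\fh' + \mathfrak{b}' = \fg$.
\item Let $z \in \bN^\circ(F)$. There are a finite Galois extension $E/F$ and a compact subset of $\bG(E)$ which meets $g^{-1} z \bH(E) g$ for every $g \in G$.
\end{enumerate}
\end{lem}

\begin{proof}
The torus $\bN^\circ/\bH$ acts on $X = \bH \backslash \bG$ by left multiplication. Apply Theorem \ref{LST} to $\bG_1 = \bG \times \bN^\circ/\bH$ and $\bB_1 = \bB \times \bN^\circ/\bH$, where $\bB$ is a Borel subgroup of $\bG_{\overline{F}}$. The torus $\bN^\circ/\bH$ lies in $\mathbf{M}$, so it preserves $Y$ and $\overline{X}_0$. Hence $\overline{X}_0$ meets every $\bG$-orbit. This torus also preserves the unique open $\bB$-orbit, which must then be $X \cap \overline{X}_0$. By parts (ii) and (iii) of Theorem \ref{LST}, a maximal torus $\mathbf{T}$ of $\bB \cap \mathbf{M}$ acts transitively on $X \cap Y$.

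The boundary $\overline{X} - X$ is a normal crossings divisor, since on $\overline{X}_0$ it is the product of $\mathbf{U}_Q$ with the boundary of the smooth toric variety $Y$. The same description shows that the Lie algebra $\mathfrak{b}$ of $\bB$ generates the logarithmic tangent bundle on $\overline{X}_0$. Thus $\fg$ generates it on $\overline{X}$. The kernels $\fh_x \subset \fg$ of the resulting surjections define an equivariant morphism from $\overline{X}$ to the Grassmannian, whose image is the closure of $\fh \cdot \bG$. We have $\fh_x + \mathfrak{b} = \fg$ for $x \in \overline{X}_0$, and this proves (i).

For (ii), since $\mathbf{T}$ is commutative and transitive on $X \cap Y$, there is $t \in \mathbf{T}(\overline{F})$ with $z \cdot y = yt$ for all $y \in X \cap Y$. Choose a finite Galois extension $E$ over which $t$ and all the data above are defined. As $\bG(E)$ is Zariski dense in $\bG$, the translates of $\overline{X}_0(E)$ under $\bG(E)$ cover the compact space $\overline{X}(E)$. Hence $\overline{X}(E) = Y(E) \Omega$ for a compact subset $\Omega \subset \bG(E)$. Given $g \in G$, write $\bH g = y \omega$ with $y \in Y(E)$ and $\omega \in \Omega$. Then
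$$\bH z g = y t \omega = \bH g \, \omega^{-1} t \omega,$$
so $\omega^{-1} t \omega \in g^{-1} z \bH(E) g$.
\end{proof}

\subsection{The definition of $\delta$}
Let $O = \bN \backslash \bG$ be the orbit of $\fh$ in the Grassmannian, with base point $o$. Blow up the closure of $O$ along the reduced complement of $O$, and let $\overline{O}$ be the normalization. This is a normal projective $\bG$-variety with an equivariant map to the Grassmannian. The complement of $O$ is the support of a $\bG$-stable effective Cartier divisor $D$, possibly zero. The line bundle $\mathcal{O}(D)$ is $\bG$-linearized, and its canonical section $s$ is invariant.

Choose a continuous norm on $\mathcal{O}(D)$ over the compact space $\overline{O}(F)$, taking values in $q^{\mathbb{Z}}$ on nonzero vectors. Set
$$\delta(g) := -\log_q \| s(og) \|.$$
This function on $N \backslash G$ is locally constant and bounded below, and it is proper by (A3).

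\begin{lem} \label{character}
Let $y \in D(F)$. The character by which the stabilizer $G_y$ acts on the line $\mathcal{O}(D)_y$ is unbounded.
\end{lem}

\begin{proof}
By (A2) it suffices to show that the corresponding algebraic character has infinite order, and for this we work over $\overline{F}$. Suppose it has order $n$. Then $\mathcal{O}(-nD)$ has a nowhere vanishing invariant section $\epsilon$ over the orbit $y\bG$. Let $W$ be the closure of this orbit. Choose an ample $\bG$-linearized line bundle $\mathcal{L}$ on $\overline{O}$ for which there is a $\bB$-eigenvector $f \in H^0(W, \mathcal{L})$ vanishing on $W - y\bG$.

For large $k$ the section $f^k \epsilon$ is regular on $W$, and the restriction maps from $\overline{O}$ to $W$ are surjective on sections of $\mathcal{L}^k$ and $\mathcal{L}^k(-nD)$. By complete reducibility, $f^k$ and $f^k \epsilon$ lift to $\bB$-eigenvectors $f_1$ and $f_2$ of the same weight. The nonzero rational function $f_2 s^n/f_1$ is $\bB$-invariant, so it is constant because $O$ is spherical. But $f_2 s^n$ vanishes on $W$ and $f_1$ does not.
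\end{proof}

\subsection{Limits of cosets}
\begin{proof}[Proof of Theorem \ref{degthm}]
After passing to a subsequence, $og_n$ converges to a point $y \in D(F)$. Its image in the Grassmannian is $\fh' = \lim \fh \cdot g_n$.

For $x \in N$ let $\mathcal{Y}^x \subset \bG \times O$ be the family whose fiber over $og$ is $g^{-1} x \bH g$. This is well defined because $\bN/\bH$ is commutative. By \cite[5.2.2]{RG} there is a blow-up $\Sigma \rightarrow \overline{O}$, centered outside $O$, such that the closure $\mathcal{H}$ of $\mathcal{Y}^1$ in $\bG \times \Sigma$ is flat over $\Sigma$. The part of $\mathcal{H} \times_\Sigma \mathcal{H}$ over $O$ is schematically dense by flatness, so $\mathcal{H}$ is a subgroup scheme. It is smooth over $\Sigma$ because $F$ has characteristic zero.

We may assume that $og_n$ converges to a point $\sigma \in \Sigma(F)$. Let $\bH''$ be the fiber of $\mathcal{H}$ over $\sigma$ and let $\bH'$ be its identity component. By smoothness the Lie algebra of $\bH'$ is $\fh'$, so $\bH'$ is spherical by Lemma \ref{toroidal} (i). The orbit of $\fh'$ lies in the boundary of the orbit of $\fh$, which gives (i). Part (ii) follows from (A3).

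For (iv), let $\beta(x, g)$ be $-\log_q$ of the norm of the isomorphism $\mathcal{O}(D)_x \rightarrow \mathcal{O}(D)_{xg}$. This is a continuous cocycle on $\overline{O}(F) \times G$. Since $s$ is invariant,
$$\delta(g_n g) - \delta(g_n) = \beta(og_n, g) \longrightarrow \beta(y, g).$$
By Lemma \ref{character} there is $\mu \in G_y \subset N'$ with $\beta(y, \mu) < 0$. The cocycle identity gives (iv).

It remains to prove (iii). Replacing $z$ by a power, we may assume $z \in \bN^\circ(F)$. By Lemma \ref{toroidal} (ii), after passing to a subsequence there are $c_n \in g_n^{-1} z \bH(E) g_n$ converging to some $c \in \bG(E)$. Each $c_n$ normalizes $\fh \cdot g_n$, so $c \in \bN'(E)$. For $\tau \in \Gal(E/F)$ we have $c_n^{-1} \tau(c_n) \in g_n^{-1} \bH(E) g_n$, and therefore $c^{-1}\tau(c) \in \bH''(E)$. The subgroup $\bH''$ is normal in $\bN'$ because $\bN'/\bH'$ is commutative. Thus $c$ defines an $F$-point of $\bN'/\bH''$. By (A2) there is $e \geq 1$ such that the coset $c^e \bH''$ contains a point $z' \in N'$.

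Blow up $\Sigma$ further so that the closure $\mathcal{Y}$ of $\mathcal{Y}^{z^e}$ is also flat, and pass to a convergent subsequence again. This does not change $\bH''$. By flatness, $\mathcal{Y}$ is stable under right multiplication by $\mathcal{H}$, and $(u,u') \mapsto u^{-1}u'$ maps $\mathcal{Y} \times_\Sigma \mathcal{Y}$ into $\mathcal{H}$. The fiber $\mathcal{Y}_\sigma$ contains $c^e = \lim c_n^e$, so as a scheme it equals $c^e \bH'' = z' \bH''$. Hence $\mathcal{Y} \rightarrow \Sigma$ is smooth at $(z', \sigma)$, and (A3) produces the sequence $z_n$.
\end{proof}

\section{Proofs}

\subsection{Compactly supported coefficients}
The following consequence of Lazard's work is well known.

\begin{lem} \label{artinian}
Let $\pi$ be an admissible representation of $G$ and let $J \subset G$ be a compact open subgroup. Every descending chain of $J$-stable subspaces of $\pi$ is eventually constant.
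\end{lem}

\begin{proof}
After shrinking $J$ we may assume it is a uniform pro-$p$ group. Every nonzero $J$-stable subspace of $\pi$ meets the finite-dimensional space $\pi^J$, so $\pi$ embeds in $C^\infty(J, C)^{\oplus r}$ for some $r$. The dual of $C^\infty(J,C)$ is $C[\![J]\!]$. This ring is noetherian because it is complete and its associated graded ring is a polynomial ring \cite[7.24]{DDMS}. Now take annihilators.
\end{proof}

If $\KK$ is a field containing $C$ and $\ell \colon \pi \rightarrow \KK$ is $C$-linear, we write $f_v(g) := \ell(gv)$ for $v \in \pi$. The subgroup in the next proposition need not be spherical.

\begin{prop} \label{keyprop}
Let $\bL \subset \bG$ be an $F$-subgroup, let $L_0 \subset L$ have finite index, and let $\psi \colon L_0 \rightarrow \KK^\times$ be a smooth character. Let $\pi$ be admissible, and let $\ell \colon \pi \rightarrow \KK$ be a nonzero $C$-linear map such that $\ell(hv) = \psi(h) \ell(v)$ for $h \in L_0$. Suppose every $f_v$ has compact support modulo $L$. Then:
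\begin{enumerate}[{\normalfont (i)}]
\item $\bL$ contains a maximal split torus of $\bG$.
\item All values of $\psi$ are algebraic over $C$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $\mathbf{S} \ltimes \mathbf{U}_0 \subset \mathbf{A} \ltimes \mathbf{U}$ as in (A1), and choose $v \in \pi$ with $\ell(v) \neq 0$. The function $f_v$ has compact support modulo $SU_0$. As $AU$ is closed in $G$, there is a compact set $\Omega \subset AU$ with
\begin{equation} \label{support}
\operatorname{supp}(f_v) \cap AU \subset S U_0 \Omega.
\end{equation}
Let $P^-$ be the minimal parabolic subgroup containing $A$ which is opposite to $U$. Let $A^+$ be the set of $a \in A$ with $|\alpha(a)| \leq 1$ for all roots $\alpha$ in $\mathbf{U}$. By \cite[1.4.4]{Casselman} there is a compact open subgroup $J$ fixing $v$ such that $J = (J \cap U)(J \cap P^-)$ and $a^{-1}(J \cap P^-)a \subset J$ for all $a \in A^+$. Therefore
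\begin{equation} \label{iwahori}
J a v \subset U a v \qquad \text{for all } a \in A^+.
\end{equation}

To prove (i), let $\lambda$ be a dominant cocharacter of $\mathbf{A}$ and put $a = \lambda(\varpi) \in A^+$. Suppose $\lambda$ does not factor through $\mathbf{S}$. Then $a^k$ tends to infinity in $A/S$. By (\ref{support}) there is $k_0 \geq 1$ such that $f_v$ vanishes on $Ua^k$ for all $k \geq k_0$. Consider the descending chain of $J$-stable subspaces
$$\pi_r := \{ w \in \pi \: : \: \ell(a^{-i} j w) = 0 \text{ for all } j \in J \text{ and } 0 \leq i \leq r \}.$$
By (\ref{iwahori}) we have $\ell(a^{-i} j a^k v) \in f_v(U a^{k-i})$. Hence $a^k v \in \pi_{k - k_0}$ for all $k \geq k_0$. On the other hand $a^k v \notin \pi_k$, as we see by taking $i = k$ and $j = 1$. This contradicts Lemma \ref{artinian}. The dominant cocharacters generate $X_*(\mathbf{A})$, so $\mathbf{S} = \mathbf{A}$.

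We now prove (ii). The divisible group $U_0$ lies in $L_0$. It is a union of pro-$p$ groups and $\KK^\times$ has no $p$-torsion, so $\psi$ is trivial on $U_0$. By (\ref{support}), the restriction of $f_v$ to $U$ is a compactly supported, locally constant function on $U_0 \backslash U$. In particular $f_v(U)$ is a finite set.

Let $a \in A^+ \cap L_0$ and suppose $\psi(a)$ is transcendental over $C$. Choose a valuation $\nu \colon \KK \rightarrow \mathbb{R} \cup \{\infty\}$ which is trivial on $C$ and satisfies $\nu(\psi(a)) = 1$. The subspaces
$$\pi'_r := \{ w \in \pi \: : \: \nu(\ell(jw)) \geq r \text{ for all } j \in J \}$$
are $J$-stable and decreasing. By Lemma \ref{artinian} they are constant for $r \geq r_0$, say, and so $\ell$ vanishes on $\pi'_{r_0}$. By (\ref{iwahori}),
$$\ell(j a^k v) \in f_v(U a^k) = f_v(a^k U) = \psi(a)^k f_v(U) \qquad \text{for all } j \in J.$$
Thus $a^k v \in \pi'_{r_0}$ for large $k$. This is impossible because $\ell(a^k v) = \psi(a)^k \ell(v) \neq 0$.

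It follows that $\psi$ is algebraic on the group generated by $A^+ \cap L_0$ and $U_0$. This group is cocompact in $L_0$ and $\psi$ is smooth, so its image has finite index in $\psi(L_0)$.
\end{proof}

\subsection{Proof of the main result}
By Lemma \ref{powers}, it suffices to prove Theorem \ref{mainthm} when $\bH$ is connected and $H_0 = H^{(m)}$. Fix $\pi$ and $m$. We argue by descending induction on $\dim \bN$. Thus we assume that
$$V' := \pi_{H'^{(m)}}$$
is finite-dimensional for every connected spherical subgroup $\bH'$ with $\dim \bN' > \dim \bN$. Let $V := \pi_{H^{(m)}}$. The groups $N$ and $N'$ act on $V$ and $V'$, respectively.

\begin{lem} \label{transfer}
Let $(g_n)$ and $\bH'$ be as in the conclusion of Theorem \ref{degthm}. If $w \in \pi$ maps to zero in $V'$, then $g_n w$ maps to zero in $V$ for all large $n$.
\end{lem}

\begin{proof}
We may assume $w = hu - u$ with $h \in H'^{(m)}$ and $u \in \pi$. Writing $h$ as a product of $m$th powers and using Theorem \ref{degthm} (ii), we find $h_n \in H^{(m)}$ with $g_n^{-1} h_n g_n \rightarrow h$. Since $u$ is a smooth vector, $g_n w = h_n g_n u - g_n u$ for large $n$.
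\end{proof}

\begin{prop} \label{fingen}
The representation of $N$ on $V$ is finitely generated.
\end{prop}

\begin{proof}
Let $W \subset \pi$ be a finite-dimensional subspace which generates $\pi$. Let $V_r \subset V$ be the span of the images of $gW$ for $\delta(g) \leq r$. Since $\delta$ is proper and bounded below on $N \backslash G$, each $V_r$ is a finitely generated $N$-subrepresentation. Their union is $V$. If no $V_r$ equals $V$, there is a sequence $(g_n)$ with $\delta(g_n) \rightarrow \infty$ such that the image of $g_n W$ is not contained in $V_{\delta(g_n) - 1}$. Apply Theorem \ref{degthm} to this sequence with $z = 1$.

As $V'$ is finite-dimensional, it is spanned by the images of $\gamma_1 W, \dots, \gamma_s W$ for some $\gamma_j \in G$. By Theorem \ref{degthm} (iv) we can choose $k$ so that $\beta(\mu^k \gamma_j) < 0$ for all $j$. The element $\mu$ acts invertibly on $V'$, so the images of the $\mu^k \gamma_j W$ also span $V'$. Hence each vector in a basis of $W$ has the same image in $V'$ as some vector in $\sum_j \mu^k \gamma_j W$.

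By Lemma \ref{transfer}, for large $n$ the image of $g_n W$ in $V$ lies in the image of $\sum_j g_n \mu^k \gamma_j W$. But $\delta(g_n \mu^k \gamma_j) < \delta(g_n)$ for large $n$, which contradicts the choice of $g_n$.
\end{proof}

Let $d$ be the order of the finite group $\Phi = H/H^{(m)}$. The elements of $N$ which centralize $\Phi$ form a subgroup $N_1$ of finite index. As $N/H$ is abelian, commutators in $N_1/H^{(m)}$ lie in $\Phi$ and are central. Consequently $d$th powers are central in $N_1/H^{(m)}$. By Lemma \ref{powers} we may therefore fix a subgroup $N_0 \subset N_1$ of finite index in $N$, containing $H^{(m)}$, such that $N_0/H^{(m)}$ is abelian. This quotient is compactly generated because $\bN/\bH$ is diagonalizable.

\begin{prop} \label{compact}
Let $\KK$ be a field containing $C$ and let $\psi \colon N_0/H^{(m)} \rightarrow \KK^\times$ be a smooth character which takes a value transcendental over $C$. Let $\ell \colon \pi \rightarrow \KK$ be a $C$-linear map with $\ell(xv) = \psi(x)\ell(v)$ for $x \in N_0$. Then every $f_v$ has compact support modulo $N$.
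\end{prop}

\begin{proof}
If not, there are $v \in \pi$ and a sequence $(g_n)$ with $\delta(g_n) \rightarrow \infty$ and $f_v(g_n) \neq 0$. Choose $z \in N_0$ with $\psi(z)$ transcendental, and apply Theorem \ref{degthm}. Write $z_n = g_n^{-1} z^e h_n g_n$ with $h_n \in H$. Since $z$ centralizes $\Phi$,
\begin{equation} \label{shift}
g_n z_n^d g_n^{-1} = (z^e h_n)^d \in z^{ed} H^{(m)}.
\end{equation}
Let $P \in C[x]$ be the characteristic polynomial of $z'^d$ on $V'$. Then $P(z'^d) v$ maps to zero in $V'$. For large $n$ we have $P(z'^d) v = P(z_n^d) v$ by smoothness. The map $\ell$ factors through $V$, so Lemma \ref{transfer} and (\ref{shift}) give
$$0 = \ell(g_n P(z_n^d) v) = P(\psi(z)^{ed}) \, f_v(g_n)$$
for large $n$. Both factors on the right are nonzero, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
By Proposition \ref{fingen}, $V$ is a finitely generated smooth representation of the compactly generated abelian group $N_0/H^{(m)}$. An open subgroup fixing a finite set of generators acts trivially on $V$. Thus $V$ is a finitely generated $C[\Gamma]$-module for a finitely generated discrete abelian quotient $\Gamma$ of $N_0/H^{(m)}$.

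Suppose $V$ is infinite-dimensional. Then its support contains a prime ideal of $C[\Gamma]$ which is not maximal. The residue field $\KK$ of this prime is not algebraic over $C$. Hence the tautological character $\psi \colon N_0 \rightarrow \Gamma \rightarrow \KK^\times$ takes a transcendental value. Since $V \otimes_{C[\Gamma]} \KK \neq 0$, there is a nonzero $C[\Gamma]$-linear map $V \rightarrow \KK$. Let $\ell$ be its composition with $\pi \rightarrow V$.

By Proposition \ref{compact} every $f_v$ has compact support modulo $N$. Proposition \ref{keyprop} (ii), applied to $N_0 \subset N$, now says that all values of $\psi$ are algebraic over $C$. This contradiction completes the induction.
\end{proof}

\section{Applications}

\subsection{Characters and Banach space representations}
\begin{proof}[Proof of Corollary \ref{maincor}]
For (i), apply (A1) to $\bH$. The character $\chi$ is trivial on $U_0$. The group $S$ is the product of a compact group and a finitely generated group, and $\overline{\mathbb{F}}_p^\times$ is torsion, so $\chi(S)$ is finite. By cocompactness $\chi(H)$ is finite. Now $\Hom_H(\pi, \chi)$ embeds in the dual of $\pi_{\ker \chi}$, and Theorem \ref{mainthm} applies.

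For (ii), let $\Pi^\circ$ be the unit ball and consider an $r$-dimensional space of continuous $H$-invariant linear forms on $\Pi$. The forms in this space which map $\Pi^\circ$ into $\mathcal{O}_K$ make up a free $\mathcal{O}_K$-module $M$ of rank $r$. An element of $M$ which induces the zero form on $\overline{\Pi}$ is divisible in $M$ by a uniformizer of $K$. Hence a basis of $M$ reduces to $r$ linearly independent forms on $\overline{\Pi}_H$. This space is finite-dimensional by Theorem \ref{mainthm}.
\end{proof}

\subsection{Periods of supersingular representations} \label{vansec}
For a parabolic $F$-subgroup $\mathbf{P} = \mathbf{M}\mathbf{U}$, let $\mathbf{P}^-$ be the opposite parabolic subgroup, with Lie algebra $\mathfrak{p}^-$. Let $A_P^+$ be the set of elements $a$ in the maximal split central torus of $M$ such that $|\alpha(a)| \leq 1$ for every root $\alpha$ in $\mathbf{U}$.

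\begin{defn}
A \emph{wavefront decomposition} for $\bH$ consists of finitely many parabolic subgroups $\mathbf{P}_i = \mathbf{M}_i \mathbf{U}_i$ and a compact set $\Omega \subset G$ such that
$$\fh + \mathfrak{p}_i^- = \fg \quad \text{for all } i, \qquad G = \bigcup_i H A_{P_i}^+ \Omega.$$
\end{defn}

If $\bH$ is the fixed group of an involution $\theta$, the polar decomposition of Benoist--Oh \cite{BO} provides a wavefront decomposition with $\theta(\mathbf{P}_i) = \mathbf{P}_i^-$. The diagonal subgroup of $\PGL_2^3$ also has one. Indeed, any three vertices of the Bruhat--Tits tree lie on the three legs of a tripod with distinct ends, and $\PGL_2(F)$ acts transitively on triples of distinct ends.

The first half of the following proof is the argument for relative cuspidality in \cite{KT}, which works over any coefficient field.

\begin{proof}[Proof of Theorem \ref{vanthm}]
We may assume $H_0 = H^{(m)}$, so that $H$ acts on $\pi_{H_0}$. Let $v \in \pi$. We claim that $gv$ maps to zero in $\pi_{H_0}$ for all $g$ outside a set which is compact modulo $HZ$.

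Suppose not. The set $\Omega v$ is finite, so there are $w \in \pi$, an index $i$, and elements $a_n \in A_{P_i}^+$, unbounded modulo $Z$, such that no $a_n w$ maps to zero. After passing to a subsequence, $\alpha(a_n) \rightarrow 0$ for some simple root $\alpha$ of $\mathbf{P}_i$. Let $\mathbf{U}$ be the unipotent radical of the corresponding maximal parabolic subgroup containing $\mathbf{P}_i$. Since $\pi$ is cuspidal, $w$ is a sum of vectors $uw' - w'$ with $u \in U$ and $w' \in \pi$.

For each such $u$ we have $a_n u a_n^{-1} \rightarrow 1$. As $\fh + \mathfrak{p}_i^- = \fg$, for large $n$ we can write $a_n u a_n^{-1} = h_n p_n$ with $h_n \in H_0$, $p_n \in P_i^-$ and $p_n \rightarrow 1$. Then $a_n^{-1} p_n a_n \rightarrow 1$ because $a_n \in A_{P_i}^+$. Hence
$$a_n u w' = h_n a_n (a_n^{-1} p_n a_n) w' = h_n a_n w'$$
for large $n$. So $a_n w$ maps to zero for large $n$, and the claim follows.

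Now suppose $\ell \colon \pi \rightarrow C$ is a nonzero $H_0$-invariant linear form. It transforms by a smooth character of $H_0 Z$, which has finite index in $(\bH\bZ)(F)$ by (A2). By the claim and Proposition \ref{keyprop} (i), $\bH\bZ$ contains a maximal split torus of $\bG$. This contradicts the hypothesis on ranks.
\end{proof}

\begin{rmrk}
The hypothesis on ranks in Theorem \ref{vanthm} cannot be omitted. The mod $p$ Steinberg representation $C^\infty(\mathbb{P}^1(F), C)/C$ of $\PGL_2(F)$ is cuspidal in our sense, and $\varphi \mapsto \varphi(0) - \varphi(\infty)$ is invariant under the diagonal torus. We do not know whether the hypothesis is necessary for supersingular representations.
\end{rmrk}

\end{document}
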